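\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Err}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\step}[1]{\vskip2mm\noindent\emph{\textbf{#1}}}

\title[Annihilation of topological singularities]{Annihilation of topological singularities in two dimensions: A mean field analysis of dipoles}
\author{Claude}
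\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the overdamped motion of $N$ positive and $N$ negative vortices, or screw dislocations, on the two-dimensional torus. The singularities interact through the exact Coulomb force, are subject to a thermal noise of intensity $\sigma$, and annihilate when they collide. For independent initial positions we identify the limit as $N\to\infty$, for all times and with an explicit rate, whenever $N\sigma^3\to\infty$. In particular, the noise may vanish in the limit.

The limit is neither of the two macroscopic models in use, in which dipoles are respectively conserved or cancelled at once. The two densities are transported in opposite directions and react at the finite rate $2\rho_+\rho_-$, independent of the noise. This is Langevin's recombination law, here obtained from a dynamics which contains no reaction parameter. It gives a closed evolution for the density of statistically stored dislocations.

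\vskip .3truecm \noindent Keywords: Topological Singularities, Dipoles, Annihilation, Mean Field Limit, Relative Entropy.
\vskip.1truecm \noindent 2020 Mathematics Subject Classification: 82C22, 35Q70, 60K35, 74C99.
\end{abstract}
\maketitle

\section*{Introduction}
In two dimensions, vortices and screw dislocations are described by points which carry a degree and interact through a logarithmic potential. Their overdamped motion is the gradient flow of the renormalized energy of \cite{BBH}. It has been derived from the Ginzburg-Landau equation, also in presence of collisions \cite{BOS,Se1}, and from lattice models \cite{ADGP}. Singularities with equal degrees repel each other, while opposite ones attract and disappear when they meet.

The limit of the signed vorticity does not see clusters with zero total degree. De Luca and Ponsiglione \cite{DP} showed how to retain such clusters in the static theory. Together with the limit vorticity $\mu$, they consider the limits of the total variations at intermediate scales. These have the form $|\mu|+2\xi$, and the energy stored by the \emph{defect measure} $\xi$ can be computed. Their analysis concerns finitely many singularities at zero temperature. Its motivation, as they point out, lies in systems where neutral clusters are abundant, such as vortex gases at positive temperature and crystals with statistically stored dislocations. In these systems the clusters contribute to the mobility of the vorticity and are consumed by annihilation, so a macroscopic theory needs an evolution law for $\xi$. The purpose of this paper is to derive that law.

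When all the degrees are equal, the limit of many singularities is well understood \cite{Du,Se2}. For two signs there are two macroscopic models. In the first one, of Groma-Balogh type \cite{GB}, the densities $\rho_+$ and $\rho_-$ move in opposite directions and are separately conserved. In the second one \cite{CRS,E,AMS}, opposite singularities cancel at once, so that $\xi=0$, and the vorticity $\kappa$ solves $\partial_t\kappa+\dive(|\kappa|E)=0$, where $E$ is the field generated by $\kappa$. On a line, the particle system with annihilation converges to an equation of the second kind \cite{MPP}. In the plane, equations of the first kind are derived in \cite{GMPS} for regularized interactions without annihilation; the same paper shows that short dipoles can prevent convergence. A stochastic system of signed Coulomb charges, in which colliding particles are not removed, is studied in \cite{MPS}. To our knowledge, no limit had been identified for the planar system with singular interaction and annihilation.

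We work on the torus $\T=\R^2/\Z^2$, with the Coulomb kernel $K=-\nabla g$, where $-\Delta g=\delta_0-1$. Initially there are $N$ singularities of each degree $b_i=\pm1$, placed independently with smooth positive probability densities $\rho^\ini_\pm$. They move according to
\begin{equation}\label{sde}
\ud z_i=\frac1N\sum_{j\neq i}b_ib_j\,K(z_i-z_j)\ud t+\sqrt{2\sigma}\ud\beta_i ,
\end{equation}
where the $\beta_i$ are independent Brownian motions. When two opposite singularities occupy the same point they are removed, and the others go on according to \eqref{sde}, with the same prefactor $1/N$. We denote by $\mu_\pm(t)$ the measures which give mass $1/N$ to each surviving singularity of degree $\pm1$.

We prove that the macroscopic behaviour is governed by
\begin{equation}\label{pde}
\partial_t\rho_\pm\pm\dive(\rho_\pm E)=\sigma\Delta\rho_\pm-2\rho_+\rho_-,\qquad E=K*(\rho_+-\rho_-).
\end{equation}
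Precisely, Theorem \ref{main} states that on every bounded time interval
$$
\EE\,\|\mu_\pm(t)-\rho_\pm(t)\|^2_{H^{-2}}\le C\,(N\sigma^3)^{-1/4},
$$
with $C$ independent of $N$ and of $\sigma\in(0,1]$. If $\sigma=\sigma_N$ tends to zero more slowly than $N^{-1/3}$, the limit is the system without diffusion. In terms of the vorticity $\kappa=\rho_+-\rho_-$ and of the defect density $\xi=\min\{\rho_+,\rho_-\}$, it reads
\begin{equation}\label{defect}
\partial_t\kappa+\dive\big((|\kappa|+2\xi)E\big)=0,\qquad
\partial_t(|\kappa|+2\xi)+\dive(\kappa E)=-4\xi(|\kappa|+\xi).
\end{equation}
Thus dipoles are neither conserved nor cancelled at once. They annihilate on the same time scale on which they are transported.

The reaction term has a simple heuristic explanation, which goes back to Langevin's theory of ions in gases \cite{L}. The relative position of two opposite singularities moves with velocity $-2K/N$, and this field has a sink of strength $2/N$ at the origin. If the density of pairs near the sink is $N^2\rho_+\rho_-$, then pairs disappear at rate $2N\rho_+\rho_-$. The problem is to justify this in the many-body system, in which collisions are decided at very small distances. Quadratic reaction terms have been derived for Brownian particles which react at a small positive distance \cite{Sz,HR}. There the rate is of capacitary origin and there are no long-range forces. Here the particles are points, and without the attraction they would never meet.

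Our proof uses the relative entropy method \cite{Y,JW}. The new observation is that the attraction and the annihilation, each of which is too singular for that method, cancel exactly in the entropy balance. As a consequence we never have to estimate the density of opposite pairs at contact. The repulsion is treated by a Gibbs weight in the reference density. This idea comes from the modulated free energy of \cite{BJW}, but our weight involves only equal singularities at short distance. The remaining singular terms are controlled by the Fisher information, in the spirit of \cite{FHM}, through a three-particle Hardy inequality.

To conclude, we stress that the noise is used in the proof, even though it leaves no trace in \eqref{defect}. We do not know whether \eqref{pde} describes the system when $N\sigma^3$ stays bounded, and in particular when $\sigma=0$; Remark \ref{low} contains a partial result which holds for arbitrarily weak noise. The case of edge dislocations, for which the cancellation mentioned above is not available in this form, is also open.

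\section{Notations and preliminary results}
We fix $T>0$ and two smooth, strictly positive probability densities $\rho^\ini_\pm$ on $\T$. Unless otherwise stated, $c$ and $C$ are positive constants which depend only on these data and on the cut-off functions chosen below. The index $b$ takes the values $+$ and $-$, identified with $\pm1$. We write $|x|$ for the distance of $x\in\T$ from the origin, and we identify small balls of $\T$ with balls of $\R^2$.

\subsection{Mollifiers and kernels}
Let $\eta\ge0$ be smooth, radial and supported in $B_{1/2}$, with $\int\eta=1$ and $\eta(0)>0$. Set $\f:=\eta*\eta$ and, for small $r>0$,
$$
\eta_r:=r^{-2}\eta(\cdot/r),\qquad \f_r:=\eta_r*\eta_r=r^{-2}\f(\cdot/r),\qquad K_r:=K*\f_r .
$$
The field $K_r$ is smooth and odd, $\dive K_r=\f_r-1$, and $|K_r(x)|\le C/|x|$. Since the components of $K$ are harmonic away from the origin, $K_r=K$ outside $B_r$. Near the origin, $K$ differs from $x/(2\pi|x|^2)$ by a smooth field.

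\subsection{Configurations}
Given $N\in\N$, let $\X$ be the disjoint union of the spaces $\T^{2n}$, $0\le n\le N$. A configuration $Z=(z_1,\dots,z_{2n})$ has degrees $b_i=+$ for $i\le n$ and $b_i=-$ for $i>n$. We set
$$
\mu_b:=\frac1N\sum_{b_i=b}\delta_{z_i},\qquad \mu:=\mu_+-\mu_-,\qquad \bar\mu:=\mu_++\mu_- .
$$
Scalar functions $f=(f_n)$ on $\X$ are symmetric under permutations of points with equal degree, and
$$
\int_\X f:=\sum_{n=0}^N\frac1{(n!)^2}\int_{\T^{2n}}f_n\ud Z .
$$
Densities of random configurations refer to this measure. On $\X$, the operators $\nabla_i$ and $\dive_i$ act on $z_i$, whereas $\nabla$ and $\dive$ act on all the variables.

\subsection{The limit system}
We write $\kappa:=\rho_+-\rho_-$ and $\bar\rho:=\rho_++\rho_-$. Since $\int\kappa=0$, we have $\dive E=\kappa$, and \eqref{pde} is equivalent to
\begin{equation}\label{pde2}
\partial_t\rho_b+bE\cdot\nabla\rho_b-\sigma\Delta\rho_b=-\rho_b\,\bar\rho .
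\end{equation}

\begin{lemma}\label{limit}
For every $\sigma\in[0,1]$, system \eqref{pde} has a unique global smooth solution $\rho^\sigma_\pm$ with initial data $\rho^\ini_\pm$. On $[0,T]$ we have $c\le\rho_\pm^\sigma\le C$, $\int\rho^\sigma_+=\int\rho^\sigma_-\le1$, and all the space derivatives of $\rho^\sigma_\pm$ are bounded uniformly in $\sigma$. Moreover $\|\rho^\sigma_\pm-\rho_\pm^{\sigma'}\|_{L^2}\le C|\sigma-\sigma'|$.
\end{lemma}
\begin{proof}
The argument is the usual one for the planar Euler equations. Local solutions in $H^s$, with $s\ge3$ an integer, are obtained by the energy method. The maximum principle in \eqref{pde2} gives first $0\le\rho_b\le\max\rho^\ini_b$, and then $\rho_b\ge e^{-Ct}\min\rho_b^\ini$. Let $I_s:=\sum_b\|\rho_b\|^2_{H^s}$. Moser's inequalities and the bound $\|\nabla E\|_{H^s}\le C\|\kappa\|_{H^s}$ yield $I_s'\le C_s(1+\|\nabla E\|_\infty)I_s$, uniformly in $\sigma$. Since $\kappa$ is bounded, $\|\nabla E\|_\infty\le C\log(e+I_s)$ (see \cite{BKM}). Hence $I_s$ grows at most like a double exponential. Uniqueness and the last claim follow from the $L^2$ energy estimate for the difference of two solutions.
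\end{proof}

\subsection{Poisson densities}
From now on $\rho_b=\rho_b^\sigma(t)$. For $Z\in\X$ and $t\in[0,T]$ we set $\nu_b:=\mu_b-\rho_b$, $\nu:=\nu_+-\nu_-$, and
$$
\Pi(Z):=e^{-N\int\bar\rho}\prod_iN\rho_{b_i}(z_i),\qquad
Y(Z):=\sum_b\|\nu_b\|_{H^{-2}}^2=\sum_b\sum_{q\in\Z^2}\frac{|\hat\nu_b(q)|^2}{(1+|q|^2)^2}.
$$
Notice that $Y\le C$. The function $\Pi$ is the restriction to $\X$ of the density of two independent Poisson processes with intensities $N\rho_\pm$.

\begin{lemma}\label{poisson}
If $f\ge0$, then $\displaystyle cN\int_\X fY\le\int_\X f\log\frac f\Pi+3$.
\end{lemma}
\begin{proof}
Let $|\psi|\le1$ and $X:=\int\psi\ud\nu_b$. For the Poisson process and $|s|\le1$,
$$
\EE\, e^{sNX}=\exp\Big(N\int(e^{s\psi}-1-s\psi)\rho_b\Big)\le e^{Ns^2}.
$$
Hence the event $\{|X|>r\}$ has probability at most $2e^{-Nr^2/4}$ for $r\le2$. Since $|X|\le2$ on $\X$, we get $\int_\X e^{NX^2/8}\Pi\le3$. Up to a constant factor, $Y$ is a convex combination of such squares $X^2$. By convexity, $\int_\X e^{cNY}\Pi\le3$. We conclude by the inequality $hy\le h\log h+e^y$, with $h=f/\Pi$ and $y=cNY$.
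\end{proof}

\section{The core radius approximation}\label{core}
In this section we show that the dynamics \eqref{sde} with annihilation is well posed, and we approximate it by a smooth one. Here $N$ and $\sigma>0$ are fixed, $T$ is arbitrary, and the constants may depend on all of them.

Given a small core radius $\e>0$, let $Z^\e_t$ be the Markov process in which $K$ is replaced by $K_\e$, and each pair of opposite singularities at $x$ and $y$ is removed at rate $\frac2N\f_\e(x-y)$. The initial law is unchanged. The density $f^\e$ of $Z^\e_t$ solves $\partial_tf^\e=\Lop f^\e$, where
\begin{gather*}
\Lop f:=\sum_i\dive_i(\sigma\nabla_if-v_if)-Rf+\Gamma f,\qquad v_i:=\frac1N\sum_{j\ne i}b_ib_jK_\e(z_i-z_j),\\
R:=2N\iint\f_\e(x-y)\ud\mu_+(x)\ud\mu_-(y),\qquad (\Gamma f)_n(Z):=\frac2N\iint\f_\e(x-y)f_{n+1}(Z,x,y)\ud x\ud y .
\end{gather*}
Here $(Z,x,y)$ is obtained by adding to $Z$ a positive singularity at $x$ and a negative one at $y$, and $f_{N+1}:=0$. The removal rate has been chosen so as to balance the compression due to the attraction. Indeed, since $\sum_{i\neq j}b_ib_j=-2n$,
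\begin{equation}\label{balance}
\dive v+R=\frac1N\sum_{i\ne j,\ b_i=b_j}\f_\e(z_i-z_j)+\frac{2n}N\ge0 .
\end{equation}
This choice is only a device, as it disappears in the limit $\e\to0$.

\begin{proposition}\label{approx}
Almost surely, the dynamics \eqref{sde} with annihilation is defined for all times: whenever the minimal distance between the singularities tends to zero, their positions have limits, and those which meet form disjoint pairs with opposite degrees. Moreover, for all $t$ outside a countable set, the measures $(\mu_+,\mu_-)$ of $Z_t^\e$ converge in law to $(\mu_+(t),\mu_-(t))$ as $\e\to0$.
\end{proposition}
\begin{proof}
We label the $2N$ initial singularities and let $\tau_i^\e\in[0,+\infty]$ be their removal times. A singularity is \emph{alive} before its removal time; afterwards we keep its position $z_i^\e$ constant.

\step{Step 1: Limit points.}
By \eqref{balance} and the maximum principle, $\|f^\e_n(t)\|_\infty\le\|f^\e_n(0)\|_\infty+\frac2N\int_0^t\|f^\e_{n+1}\|_\infty$. Hence
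\begin{equation}\label{sup}
\|f^\e_{N-j}(t)\|_\infty\le (N!)^2\,\|\rho^\ini_+\|_\infty^N\|\rho^\ini_-\|_\infty^N\,\frac{(2t/N)^j}{j!}.
\end{equation}
In particular, on the event that some given singularities are alive at time $t\le T$, their positions have a density bounded independently of $\e$ and $t$. It follows that the drifts are bounded in $L^{3/2}$ with respect to time and probability, so the paths $z_i^\e$ are tight.

By Skorokhod's theorem we may assume that, along a subsequence, the paths, the Brownian motions, the removal times and the pairing of the removed singularities converge almost surely. Let $z_i$ and $\tau_i$ be the limits. The bound on the densities passes to the limit for almost every $t$, so the living singularities are distinct at almost every time. Therefore the drifts converge almost everywhere and in $L^1$, and the living singularities satisfy \eqref{sde} in integral form. If $\tau_i<+\infty$, then $i$ has a \emph{partner} $j$ of opposite degree, with $\tau_j=\tau_i$ and $z_j(\tau_i)=z_i(\tau_i)$.

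\step{Step 2: Collisions.}
We claim that almost surely, in $[0,T]$,
\begin{itemize}
\item[(a)] three singularities never meet at a time $t\le\min\{\tau_i,\tau_j,\tau_l\}$;
\item[(b)] two equal singularities never meet at a time $t\le\min\{\tau_i,\tau_j\}$;
\item[(c)] two opposite singularities never meet at a time $t<\min\{\tau_i,\tau_j\}$.
\end{itemize}
In each case we apply It\^o's formula to the approximating process and use \eqref{sup}.

For (a), take the function $\psi((z^\e_j-z^\e_i)/\delta,(z^\e_l-z^\e_i)/\delta)$, where $\psi\ge0$ is a cut-off function on $\R^4$ equal to $1$ near the origin. We stop when it reaches the value $1$, or when one of the three singularities is removed. The initial value has expectation $O(\delta^4)$, and the drift and the second order terms have expectation $O(\delta^2)$. So the value $1$ is reached with probability $O(\delta^2)$, uniformly in $\e$. Letting $\e\to0$ and then $\delta\to0$ we obtain (a).

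For (b), let $w:=z_i^\e-z_j^\e$ and take $\psi(\log|w|/\log\delta)$, where $\psi$ is smooth and non-decreasing, $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,+\infty)$. As a function of $w$, it has Laplacian of $L^1$ norm $O(1/|\log\delta|)$ and gradient of $L^1$ norm $O(\delta)$. The mutual repulsion is, up to a bounded field, radial and outward, and this radial part gives a non-positive contribution. The remaining drift contributes $O(\delta)$. We conclude as before.

For (c), let $g_\e:=-\frac1{2\pi}\log|\cdot|*\f_\e$ on $\R^2$, and set
$$
u_\e:=\exp\Big(-\frac{g_\e}{\sigma N}\Big),\qquad\gamma:=\frac1{2\pi\sigma N}.
$$
The function $u_\e$ is radial and non-decreasing, equals $|w|^\gamma$ for $|w|\ge\e$, and satisfies
\begin{equation}\label{twobody}
2\sigma\Delta u_\e+\frac2N\nabla g_\e\cdot\nabla u_\e-\frac2N\f_\e u_\e=0 .
\end{equation}
Let $\e<\delta'<\delta$, with $\delta$ small. Consider the process which equals $u_\e(w)$ while $i$ and $j$ are both alive, and $0$ afterwards. We follow it from the first time at which $|w|\le\delta'$ until $|w|=\delta$, or until time $T$. By \eqref{twobody}, the noise, the radial attraction and the mutual removal give a martingale. Removals involving a third singularity decrease the process. The remaining drift contributes at most $C\int_{B_\delta}|\nabla u_\e|\le C\delta^{1+\gamma}$ to the expectation. Hence, with probability at least $1-(\delta'/\delta)^\gamma-C\delta$, the two singularities do not come within distance $\delta'$ and then reach distance $\delta$ while both alive. If the event excluded in (c) occurs, then the limit paths separate again while both alive, since they are distinct at almost every time. Sending $\e$, $\delta'$ and $\delta$ to zero, in this order, we obtain (c).

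\step{Step 3: Conclusion.}
Suppose that $i$ and $j$ meet at a time $t\le\min\{\tau_i,\tau_j\}$. By (b) they are opposite. By (c) one of them is removed at time $t$, and by (a) its partner is the other one. So the limit process removes exactly the colliding pairs. Between collisions it solves an equation with locally Lipschitz drift and additive noise. It is therefore determined by the initial positions and the Brownian paths, and it coincides with the dynamics in the statement. In particular its law does not depend on the subsequence. The measures $\mu_\pm$ converge at every time $t$ which is not an atom of the law of some $\tau_i$.
\end{proof}

\section{Entropy production}\label{prod}
In this section we introduce the reference density and prove two estimates which hold at each configuration. The constants are again independent of $N$, $\sigma$ and $\e$. Given $\sigma\in(0,1]$, we set
$$
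\omega:=(N\sigma^3)^{-1/4},\qquad \ell:=\sigma\omega ,
$$
and we assume that $\omega\le1/20$ and $0<\e\le\ell$. Notice that
\begin{equation}\label{scales}
\frac{\ell^2}\sigma=\frac1{N\ell^2}=\sigma\omega^2,\qquad \sigma^{-3}\le N,\qquad \frac1{\sigma\ell^2}\le N,\qquad N\sigma\omega\ge N^{2/3}.
\end{equation}

Let $k$ be the radial solution of $-\Delta k=\f_\e-\f_\ell$ which vanishes outside $B_\ell$, and let $d(x):=(|x|^2+\e^2)^{1/2}$. By Gauss' formula,
\begin{equation}\label{k}
K_\e=K_\ell-\nabla k,\qquad 0\le k\le\frac1{2\pi}\log\frac\ell{|x|}\ \text{ in }B_\ell,\qquad|\nabla k|\le \frac C{d}.
\end{equation}
The reference density is
$$
G:=\Pi\, e^{-\Phi}\le\Pi,\qquad\text{where}\quad\Phi(Z):=\frac1{2\sigma N}\sum_{i\ne j,\ b_i=b_j}k(z_i-z_j).
$$
We set $a_b:=\nabla\log\rho_b$, $A_b:=-\nabla k*\mu_b$ and $F:=K_\ell*\mu$. For $b=b_i$, with all the fields evaluated at $z_i$, we have
\begin{equation}\label{drift}
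v_i=bF+A_b-A_{-b},\qquad\nabla_i\log G=a_b+\sigma^{-1}A_b .
\end{equation}

We now define the quantities which measure concentration. Let $\zeta:=\zeta_0(\cdot/\ell)$, where $\zeta_0\in C_c^\infty(B_2;[0,1])$ is radial and equals $1$ on $B_1$. With $\zeta_{ij}:=\zeta(z_j-z_i)$ and $d_{ij}:=d(z_j-z_i)$, let
$$
P:=\frac1{N^2}\sum_{i\ne j}\frac{\zeta_{ij}}{d_{ij}},\qquad
S:=\frac1{N^3}\sum_{i,j,l\text{ distinct}}\frac{\zeta_{ij}\zeta_{il}}{d_{ij}d_{il}},\qquad U:=P+\frac S\sigma .
$$
By \eqref{k}, and since $\nabla k(0)=0$,
\begin{equation}\label{A}
|A_\pm(z_i)|\le\frac CN\sum_{j\neq i}\frac{\zeta_{ij}}{d_{ij}},\qquad
\int(|A_+|+|A_-|)\ud\bar\mu\le CP,\qquad\int|A_+||A_-|\ud\bar\mu\le CS .
\end{equation}
Furthermore, let
\begin{gather*}
m(x):=\bar\mu(B_{2\ell}(x)),\qquad\lambda(x):=\frac{\bar\mu(B_{4\ell}(x))}{\ell^2},\qquad m_*:=\max_{x\in\T}\int\zeta\Big(\frac{z-x}4\Big)\ud\bar\mu(z),\\
D:=\sum_b\|\eta_\ell*\nu_b\|_{L^2}^2,\qquad Q:=\ell\|\lambda\|_{L^2}^2+\frac{\ell^2}\sigma\|\lambda\|_{L^3}^3 ,
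\end{gather*}
where $\zeta(\cdot/4)$ is understood as a function supported in $B_{8\ell}$. Then $m\le\ell^2\lambda\le m_*\le2$, and $m_*\ge1/N$ unless $Z$ is empty. Since $m(x)\le\ell^2\lambda(y)$ for $y\in B_{2\ell}(x)$, Fubini's theorem gives, for $p=1,2$ and any $\psi\ge0$,
\begin{equation}\label{fub}
\int m(x)^p\Big(\ell^{-2}\int_{B_{2\ell}(x)}\psi\Big)\ud\bar\mu(x)\le \ell^{2p}\int\lambda^{p+1}\psi .
\end{equation}
Since $\eta(0)>0$, the function $\lambda$ is bounded by $C$ times a sum of $C$ translates of $\eta_\ell*\bar\mu$. Moreover $|\eta_\ell*\nu_b|\le C(1+m_*\ell^{-2})$. Therefore
$$
\|\lambda\|_{L^2}^2\le C(1+D),\qquad\|\lambda\|_{L^3}^3\le C+C(1+m_*\ell^{-2})D .
$$
Using these bounds, or else $\lambda\le2\ell^{-2}$ and $\int\lambda\le C$, we deduce from \eqref{scales} that
\begin{equation}\label{Q}
Q\le C\sigma\omega+C\Big(\omega+\frac{m_*}\sigma\Big)D\qquad\text{and}\qquad Q\le CN .
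\end{equation}

The next lemma is where the reaction term of \eqref{pde} is identified.

\begin{lemma}\label{source}
There is a constant $C_1>0$ such that, on $[0,T]\times\X$,
$$
\frac{\Lop G-\partial_tG}{NG}\le-\frac12D+C_1U+C\,(Y+Q+\sigma\omega).
$$
\end{lemma}
\begin{proof}
By \eqref{drift}, $\sigma\nabla_iG-v_iG=G\,X_b(z_i)$, where $b=b_i$ and $X_b:=\sigma a_b-bF+A_{-b}$. Hence
\begin{equation}\label{split}
\frac{\Lop G-\partial_tG}{NG}=\frac1N\sum_i\dive_i\big(X_{b_i}(z_i)\big)+\sum_b\int X_b\cdot\Big(a_b+\frac{A_b}\sigma\Big)\ud\mu_b-\frac RN+\frac{\Gamma G}{NG}-\frac{\partial_tG}{NG}.
\end{equation}

\step{Step 1: The cancellation.}
In the first sum of \eqref{split}, the fields $A_{-b}$ contribute $2\iint(\f_\e-\f_\ell)(x-y)\ud\mu_+\ud\mu_-$. The part with $\f_\e$ is exactly $R/N$. The fields $-bF$ contribute
$$
-\frac1{N^2}\sum_{i\ne j}b_ib_j\big(\f_\ell(z_i-z_j)-1\big)\le-\iint\f_\ell(x-y)\ud\mu\ud\mu+\frac C{N\ell^2}.
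$$
When we add these terms, the interaction between opposite singularities disappears, and we get
\begin{equation}\label{cancel}
\frac1N\sum_i\dive_i\big(X_{b_i}(z_i)\big)-\frac RN\le\sum_b\Big(\sigma\int\dive a_b\ud\mu_b-\|\eta_\ell*\mu_b\|_{L^2}^2\Big)+C\sigma\omega .
\end{equation}
Since $k\ge0$, we have $G(Z,x,y)\le N^2\rho_+(x)\rho_-(y)G(Z)$, whence
\begin{equation}\label{gain}
\frac{\Gamma G}{NG}\le2\int\rho_+\rho_-+C\ell .
\end{equation}

\step{Step 2: The short-range terms.}
The terms in the second sum of \eqref{split} which contain $A_\pm$ are
$$
\sum_b\int a_b\cdot(A_++A_-)\ud\mu_b+\frac1\sigma\int A_+\cdot A_-\ud\bar\mu-\frac1\sigma\sum_bb\int F\cdot A_b\ud\mu_b .
$$
By \eqref{A}, the first two are bounded by $CU$. Since $\nabla k$ is odd,
$$
\Big|\int F\cdot A_b\ud\mu_b\Big|=\frac12\Big|\iint(F(x)-F(y))\cdot\nabla k(x-y)\ud\mu_b\ud\mu_b\Big|\le C\int m(x)\sup_{B_\ell(x)}|\nabla F|\ud\bar\mu(x).
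$$
We have $\nabla F=\eta_\ell*\Psi$, with $\Psi:=\nabla(K*\eta_\ell*\mu)$. So the supremum is at most $C\ell^{-2}\int_{B_{2\ell}(x)}|\Psi|$. Moreover $\|\Psi\|_{L^3}\le C\|\lambda\|_{L^3}$ by the Calder\'on-Zygmund inequality. By \eqref{fub} and H\"older's inequality, the third term is bounded by $C\sigma^{-1}\ell^2\|\lambda\|_{L^3}^3\le CQ$.

\step{Step 3: The mean field terms.}
By \eqref{pde2},
$$
\frac{\partial_tG}{NG}=\sum_b\int\partial_t\log\rho_b\ud\nu_b=\sum_b\int\Big(\sigma\frac{\Delta\rho_b}{\rho_b}-bE\cdot a_b-\bar\rho\Big)\ud\nu_b .
$$
We insert this identity, \eqref{cancel} and \eqref{gain} in \eqref{split}. The terms with a factor $\sigma$ cancel, because $\dive a_b+|a_b|^2=\Delta\rho_b/\rho_b$ and $\int\Delta\rho_b=0$. The transport terms are
$$
-\sum_bb\int(F-E)\cdot a_b\ud\mu_b-\int E\cdot\nabla\kappa .
$$
Here $-\int E\cdot\nabla\kappa=\int\kappa^2$ and $F-E=K_\ell*\nu+O(\ell)$. We write $\mu_b=\rho_b+\nu_b$. Since $\nu$ has zero mass, $-\int(K_\ell*\nu)\cdot\nabla\kappa=\int\kappa\ud\nu+O(\ell)$. Hence, up to the terms of Step 2 and to an error $C\sigma\omega$, the right-hand side of \eqref{split} is at most
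\begin{equation}\label{mf}
-\sum_b\|\eta_\ell*\mu_b\|_{L^2}^2+\int(2\rho_+\rho_-+\kappa^2)+\sum_b\int(\bar\rho+b\kappa)\ud\nu_b-\sum_bb\int(K_\ell*\nu)\cdot a_b\ud\nu_b .
\end{equation}
Now $2\rho_+\rho_-+\kappa^2=\rho_+^2+\rho_-^2$ and $\bar\rho+b\kappa=2\rho_b$, while
$$
\|\eta_\ell*\mu_b\|_{L^2}^2=\|\eta_\ell*\nu_b\|_{L^2}^2+2\int\rho_b\ud\nu_b+\int\rho_b^2+O(\ell).
$$
So the first three terms in \eqref{mf} add up to $-D+O(\ell)$.

As for the last term, $\int(K_\ell*\nu)\cdot a_b\ud\nu_b=\int(K*\eta_\ell*\nu)\cdot\big(\eta_\ell*(a_b\nu_b)\big)$. By interpolation between $L^2$ and $H^{-2}$, the first factor has $L^2$ norm at most $CD^{1/4}Y^{1/4}$. The second factor differs from $a_b\,(\eta_\ell*\nu_b)$ by at most $C\ell(1+\lambda)$, so its $L^2$ norm is at most $C(D^{1/2}+\ell)$. By Young's inequality, the last term in \eqref{mf} is bounded by $\frac12D+CY+C\ell^2$. This concludes the proof.
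\end{proof}

The singular quantity $U$ will be absorbed by the Fisher information. To this end we write it, up to small errors, as a divergence.

\begin{lemma}\label{hardy}
There is a smooth vector field $W^0=(W^0_j)$ on $\X$ such that
\begin{itemize}
\item[(i)] $N^{-1}\dive W^0\ge U-CQ$;
\item[(ii)] $N^{-1}\sum_j|W_j^0|\le C\ell\, U$;
\item[(iii)] $N^{-1}|W^0\cdot\nabla\log G|\le C(\ell+m_*/\sigma)\,U$;
\item[(iv)] $(N\sigma)^{-1}|W^0|^2\le C(m_*/\sigma+m_*^2/\sigma^2)\,U$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $e(x):=x/d(x)=\nabla d(x)$, so that $|e|\le1$ and $\dive e\ge1/d$. We set $W^0:=W'+4\sigma^{-1}W''$, where
$$
W_j':=\frac1N\sum_{i\ne j}\zeta_{ij}\,e(z_j-z_i),\qquad
W_j'':=\frac1{N^2}\sum_{i,l:\ i,j,l\text{ distinct}}\zeta_{ij}\zeta_{il}\,\frac{e(z_j-z_i)}{d_{ij}+d_{il}} .
$$

\step{Step 1: Proof of (i).}
By \eqref{fub} with $\psi=1$,
$$
N^{-1}\dive W'\ge P-C\ell^{-1}\int m\ud\bar\mu\ge P-C\ell\|\lambda\|_{L^2}^2 .
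$$
Moreover,
$$
\dive_j\frac{e(z_j-z_i)}{d_{ij}+d_{il}}\ge\frac1{d_{ij}(d_{ij}+d_{il})}-\frac1{(d_{ij}+d_{il})^2}=\frac{d_{il}^2}{d_{ij}d_{il}(d_{ij}+d_{il})^2}.
$$
The average of the last expression and of the one with $j$ and $l$ exchanged is at least $1/(4d_{ij}d_{il})$. On the support of $\nabla\zeta$ we have $d\ge\ell$. Therefore
$$
N^{-1}\dive W''\ge\frac S4-C\ell^{-2}\int m^2\ud\bar\mu\ge\frac S4-C\ell^2\|\lambda\|_{L^3}^3,
$$
and (i) follows.

\step{Step 2: Proof of (ii) and (iv).}
On the support of $\zeta$ we have $d\le3\ell$, so that $1\le3\ell/d_{ij}$ and $(d_{ij}+d_{il})^{-1}\le3\ell/(d_{ij}d_{il})$. This gives $N^{-1}\sum|W'_j|\le3\ell P$ and $N^{-1}\sum|W_j''|\le3\ell S$, whence (ii). Since $|W_j'|\le m_*$, we also have $N^{-1}|W'|^2\le3\ell m_*P$. For each $j$ we have $N^{-2}\sum_{i,l}\zeta_{ij}\zeta_{il}\le m_*^2$, so the Cauchy-Schwarz inequality yields $N^{-1}|W''|^2\le m_*^2S$. This proves (iv).

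\step{Step 3: Proof of (iii).}
We use \eqref{drift}. The terms with $a_b$ are bounded by (ii). By \eqref{A}, $N^{-1}\sum_j|W_j'||A_{b_j}(z_j)|\le Cm_*P$ and
$$
\frac1N\sum_j|W_j''||A_{b_j}(z_j)|\le\frac C{N^4}\sum_{i,j,l\text{ distinct}}\ \sum_{h\ne j}\frac{\zeta_{ij}\zeta_{il}\zeta_{jh}}{(d_{ij}+d_{il})\,d_{jh}} .
$$
If $h\neq i$, the denominator is at least $d_{ji}d_{jh}$; summing first over $l$, these terms give at most $Cm_*S$. If $h=i$, the denominator is at least $d_{il}d_{ij}$, and these terms give at most $CS/N\le Cm_*S$. This proves (iii).
\end{proof}

\section{The mean field limit}
We are now in a position to state and prove the main result. We recall that $\mu_\pm(t)$ refer to the dynamics \eqref{sde} with annihilation at collisions, and that $\rho^\sigma_\pm$ is the solution of \eqref{pde} given by Lemma \ref{limit}.

\begin{theorem}\label{main}
Let $\rho^\ini_\pm$ be smooth, strictly positive probability densities on $\T$. Let the initial configuration consist of $2N$ independent points, $N$ of degree $+1$ with law $\rho^\ini_+$ and $N$ of degree $-1$ with law $\rho_-^\ini$. The following statements hold.
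\begin{itemize}
\item[] (\textbf{Error estimate}) For every $T>0$ there is $C>0$ such that, for all $N\in\N$ and $\sigma\in(0,1]$,
\begin{equation}\label{rate}
\sup_{0\le t\le T}\ \sum_b\EE\,\|\mu_b(t)-\rho^\sigma_b(t)\|_{H^{-2}}^2\le C\,(N\sigma^3)^{-1/4}.
\end{equation}
\item[] (\textbf{Convergence}) Let the noise intensities $\sigma_N\in(0,1]$ satisfy $\sigma_N\to\sigma\in[0,1]$ and $N\sigma_N^3\to+\infty$, and let $\rho_\pm:=\rho^\sigma_\pm$. Then for every $t\ge0$, in probability:
\begin{itemize}
\item[(1)] Densities: $\mu_\pm(t)$ weak star converge to $\rho_\pm(t)$.
\item[(2)] Vorticity and defect measure: $\mu_+(t)-\mu_-(t)$ weak star converges to $\kappa(t)$, and its total variation to $|\kappa(t)|+2\xi(t)$, where $\xi=\min\{\rho_+,\rho_-\}>0$.
\item[(3)] Annihilations: the number of collisions up to time $t$, divided by $N$, converges to $2\int_0^t\int_\T\rho_+\rho_-$.
\end{itemize}
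\end{itemize}
\end{theorem}

\begin{proof}
Since $Y\le C$, in proving \eqref{rate} we may assume that $\omega=(N\sigma^3)^{-1/4}$ is smaller than a constant $\omega_0$, to be chosen. Then $N\ge\omega_0^{-4}$ is large. We first consider the process $Z^\e$ of Section \ref{core}, with $\e\le\ell$.

\step{Step 1: Good and bad configurations.}
Let $\theta\in(0,1)$, to be chosen, and set
$$
M:=\theta\sigma,\qquad L:=NM\ge\theta N^{2/3},\qquad\chi:=\min\{1,(2-m_*/M)_+\},\qquad W:=2C_1\chi W^0 .
$$
The function $\chi$ is Lipschitz continuous on $\X$, with $|\nabla_j\chi|\le C/(L\ell)$. We define
$$
\Err:=\frac1N\Big(\frac{\Lop G-\partial_tG}G-\dive W-W\cdot\nabla\log G+\frac{|W|^2}{4\sigma}\Big).
$$
On $\{m_*\le M\}$ we have $\chi=1$ and, almost everywhere, $\nabla\chi=0$. There, by Lemma \ref{source}, Lemma \ref{hardy} and \eqref{Q},
$$
\Err\le-\frac12D-C_1U+C(\omega+\theta)(D+U)+C(Y+\sigma\omega),
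$$
with $C$ independent of $\theta$. We fix $\theta$, and take $\omega_0$ small, so that $C(\omega_0+\theta)\le\min\{\frac12,C_1\}$. On $\{m_*>M\}$ we use the same lemmas with $m_*\le2$ and $Q\le CN$, and we bound the term with $\nabla\chi$ by Lemma \ref{hardy} (ii). In view of \eqref{scales}, this gives
$$
\Err\le CN+C\sigma^{-2}U\le CN(1+P+S).
$$
Altogether, almost everywhere,
\begin{equation}\label{point}
N\Err\le CN(Y+\sigma\omega)+CV,\qquad\text{where}\quad V:=N^2(1+P+S)\,\mathbf 1_{\{m_*>M\}} .
\end{equation}

We claim that
\begin{equation}\label{rare}
e^L\int_\X VG\le C .
\end{equation}
Indeed, if $m_*>M$, then one out of $C\ell^{-2}$ fixed balls of radius $9\ell$ contains more than $L$ singularities. For the Poisson process, the number of points in such a ball has mean at most $CN\ell^2$. If $\omega_0$ is small enough, it follows that
$$
\int_{\{m_*>M\}}\Pi\le C\ell^{-2}\Big(\frac{CN\ell^2}L\Big)^L\le C\ell^{-2}(C\omega^2)^L\le CNe^{-6L}.
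$$
The function $1/|x|$ belongs to $L^{3/2}(\T)$, and $c\le\rho_b\le C$. Hence $P$ and $S$ are bounded in $L^{3/2}(\Pi)$, uniformly in $\e$. By H\"older's inequality and $G\le\Pi$, the left-hand side of \eqref{rare} is at most $CN^3e^{-L}\le C$.

\step{Step 2: The entropy inequality.}
We kill the process $Z^\e$ at rate $V$. That is, we let $f$ solve
$$
\partial_tf=\Lop f-Vf,\qquad f(0)=f^\e(0).
$$
For fixed $\e$ the function $V$ is bounded and $\Lop$ has smooth coefficients. So $f$ is a strong solution, with two space derivatives in every $L^p$, and it is positive for $t>0$. This justifies the computations below. We have $0\le f\le f^\e$, and the lost mass $p(t):=1-\int_\X f$ satisfies $p'=\int_\X Vf$. Set
$$
h:=\frac fG,\qquad H(t):=\int_\X f\log h .
$$
Let $\Lop^*$ be the generator of $Z^\e$, which is the adjoint of $\Lop$. By the chain rule for its diffusive part, and by $\log s\le s-1$ for its jumps,
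$$
\Lop^*\log h\le\frac{\Lop^*h}h-\sigma|\nabla\log h|^2 .
$$
Since $\int_\X\Lop f=0$ and $\int_\X f\,\Lop^*h/h=\int_\X h\,\Lop G$, we obtain
$$
H'\le-\sigma\int_\X f|\nabla\log h|^2+\int_\X f\,\frac{\Lop G-\partial_tG}G-\int_\X Vf(1+\log h).
$$
Now $-\sigma|\nabla\log h|^2\le W\cdot\nabla\log h+|W|^2/(4\sigma)$, and an integration by parts gives
$$
\int_\X f\,W\cdot\nabla\log h=-\int_\X f\,(\dive W+W\cdot\nabla\log G).
$$
Moreover $-h(1+\log h)\le-Lh+e^L$ for every $h>0$. Therefore
\begin{equation}\label{ent}
H'\le N\int_\X f\Err-L\int_\X Vf+e^L\int_\X VG .
\end{equation}

\step{Step 3: Proof of the error estimate.}
Since $G\le\Pi$, Lemma \ref{poisson} gives
\begin{equation}\label{YH}
0\le cN\int_\X fY\le H+3 .
\end{equation}
If $\omega_0$ is small, then $L$ is larger than twice the constant in \eqref{point}. Set $J:=H+3+\frac L2p$. By \eqref{point}, \eqref{rare}, \eqref{ent} and \eqref{YH},
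$$
J'\le CJ+CN\sigma\omega .
$$
At time zero $f$ is concentrated on $n=N$, where $f/\Pi=(N!)^2e^{2N}N^{-2N}\le e^2N$. By \eqref{k} we have $\int k\le C\ell^2$, so that $\int_\X f(0)\Phi\le CN\ell^2/\sigma$. By \eqref{scales}, $J(0)\le CN\sigma\omega$. Gronwall's lemma yields $J\le CN\sigma\omega$ on $[0,T]$. Hence $\int_\X fY\le C\sigma\omega$ and $p\le2J/L\le C\omega$. Since $Y\le C$ and $f\le f^\e$, we conclude that
$$
\EE\,Y(Z_t^\e)=\int_\X f^\e Y\le\int_\X fY+Cp\le C\omega\qquad\text{for all }t\in[0,T]\text{ and }\e\le\ell .
$$
The functional $Y$ is bounded and weak star continuous in $(\mu_+,\mu_-)$. Letting $\e\to0$ and using Proposition \ref{approx}, we obtain the bound in \eqref{rate} for all but countably many $t$. It extends to every $t$ by the right continuity of $\mu_\pm$, since $T$ is arbitrary.

\step{Step 4: Proof of the convergence.}
Statement (1) follows from \eqref{rate} and from the last claim of Lemma \ref{limit}, since the measures have mass at most one. The surviving singularities occupy distinct points, so the total variation of the vorticity is $\mu_++\mu_-$. As $\rho_++\rho_-=|\kappa|+2\xi$ and $\rho_\pm>0$, this gives (2). Finally, the number of collisions is $N(1-\mu_+(t)(\T))$, and (3) follows by integrating \eqref{pde}.
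\end{proof}

\begin{remark}
If $\rho_\pm^\ini\equiv1$, the fraction of singularities which survive at time $t$ converges to $1/(1+2t)$.

For general data, the reaction term also affects the vorticity. Let $\sigma=0$ and $\kappa(0)\not\equiv0$. At time zero, $\partial_t\kappa$ differs from the value prescribed by the model with instantaneous cancellation by $-\dive(2\xi E)$. Likewise, $\partial_t^2\kappa$ differs from the value prescribed by the conservative model by $\dive(4\rho_+\rho_-E)$. Neither difference vanishes identically, as one sees by testing with the potential of $E$.
\end{remark}

\begin{remark}\label{low}
The bound \eqref{sup} does not depend on $\sigma$. Let $\rho^\ini_\pm\equiv1$. By \eqref{sup} and Proposition \ref{approx}, for every $\sigma>0$ the probability of exactly $j$ collisions up to time $t$ is at most $(2Nt)^j/j!$. So, for any sequence $\sigma_N>0$ and any $\alpha>2et$, the probability that more than $\alpha N$ pairs have annihilated by time $t$ tends to zero. For these data, instantaneous cancellation is therefore excluded however weak the noise is. The identification of the exact rate for such sequences remains open.
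\end{remark}

\end{document}
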